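\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tcolorbox,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}{Invariant}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\newtcolorbox{algbox}[1]{title={#1}}

\title{Regularized Barrier Algorithm for Approximate\\ Maximum Weight Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds a $(1-\eps)$-approximate maximum weight matching of a bipartite graph with $m$ edges in expected time $O(m\eps^{-1/2}\log^{11/2}(2/\eps))$. The bound has no further dependence on the size of the graph or on the weights. The best previous bound linear in $m$ was $O(m\eps^{-1})$, due to Hopcroft and Karp for unit weights and to Zheng and Henzinger for arbitrary weights. The algorithm minimizes a short sequence of regularized barrier functions by coordinate descent, using a data structure built from spanning forests.
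\end{abstract}

\section{Introduction}

Consider a simple bipartite graph $G=(U\cup V,E)$ with $n$ vertices, $m$ edges and edge weights $w(e)\ge0$. Write $\OPT$ for the weight of a \emph{maximum weight matching} (MWM) of $G$. A matching $M$ is \emph{$(1-\eps)$-approximate} if $w(M)\ge(1-\eps)\OPT$. For fixed $\eps$ such a matching can be found in linear time. We study how the cost per edge depends on $\eps$.

For unit weights, stopping the 1973 algorithm of Hopcroft and Karp \cite{HK} after $O(\eps^{-1})$ phases gives time $O(m\eps^{-1})$. Duan and Pettie \cite{DP} obtained $O(m\eps^{-1}\log\eps^{-1})$ for arbitrary weights, also in non-bipartite graphs. Zheng and Henzinger \cite{ZH} removed the logarithm in the bipartite case with their multiplicative auction algorithm. See \cite{Chen} for a recent account of approximate matching in this and other models.

We lower the exponent of $\eps^{-1}$ from $1$ to $1/2+o(1)$. To our knowledge, no bound $O(m\eps^{-c})$ with $c<1$ was known for all bipartite graphs, even for unit weights and even allowing factors polylogarithmic in $n$.

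\subsection{Exact algorithms}
For polynomially bounded integer weights, bipartite MWM can be solved exactly in time $\widetilde O(m+n^{3/2})$ \cite{BLN}, and in time $m^{1+o(1)}$ by the minimum cost flow algorithm of Chen et al.\ \cite{CKL} and its successors. When $\eps$ is polynomially small in $m$, the almost-linear bound is better than both $O(m\eps^{-1})$ and ours. However, the factor $m^{o(1)}$ in \cite{CKL} grows faster than every power of $\log m$, whereas our cost per edge depends on $\eps$ alone.

\subsection{Linear program for MWM}
Let $W=U\cup V$. The matching LP and its dual are
\[
\max\Big\{w^Tx : x\ge0,\ \sum_{e\ni v}x_e\le1\ \ \forall v\in W\Big\},\qquad
\min\Big\{|y| : y\ge0,\ y_u+y_v\ge w(uv)\ \ \forall uv\in E\Big\},
\]
where $|y|=\sum_v y_v$. We call a feasible $y$ a \emph{cover}. By Egerv\'ary's theorem both programs have value $\OPT$. This is the only result on matchings that our proofs assume.

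\subsection{First-order methods}
The packing LP solver of Allen-Zhu and Orecchia \cite{AO} finds an approximate fractional matching in time $\widetilde O(m\eps^{-1})$, so its dependence on $\eps$ is again linear.

We borrow two ideas from first-order methods for undirected flows. Sherman \cite{She} penalizes unrouted demand through a family of cuts and routes the final remainder on a spanning tree. Kelner et al.\ \cite{KOSZ} and Lee and Sidford \cite{LS} combine spanning trees with coordinate descent, whose cost depends on an average over the edges and not on the worst direction. Our inner loop is a variant of accelerated proximal coordinate descent \cite{FR,QR} with the square-root sampling of \cite{AQRY}.

\subsection{Barrier methods}
The closest work in spirit is the line of interior point algorithms for unit capacity flows begun by M\k{a}dry \cite{Mad}, which reached time $m^{4/3+o(1)}$ \cite{KLS,AMV}. The algorithm of \cite{KLS} takes about $m^{1/3}$ steps to reach additive error about $m^{1/3}$. At $\eps=m^{-2/3}$ this is the same square-root trade-off as ours, but each of those steps calls an $\ell_2$-$\ell_p$ flow solver that costs $m^{1+o(1)}$. Adding quadratic terms to a barrier function, as we do, is a familiar way to stabilize interior point codes \cite{AG}.

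\subsection{Our contribution}
We keep a primal vector $x$ and a cover with slacks $s_e$, and regularize the barrier problem as follows.
\begin{center}\itshape
Give edge $e$ a quadratic cost of curvature about $s_e$, and replace the degree constraints\\ by a quadratic penalty whose curvature along $e$ is at most about $1/x_e$.
\end{center}
For weights in $[0,1]$ there are optimal primal and dual solutions with entries in $[0,1]$. For this reason both changes cost only a small fraction of the current duality gap. The ratio of the two curvatures is $1/(x_es_e)$. In a sparse graph with gap $\mu n$, the barrier keeps this ratio near $1/\mu$, so about $\mu^{-1/2}$ passes of accelerated coordinate descent shrink the gap by a constant factor. Random barrier weights extend the bound to graphs of any density.

\begin{theorem}\label{thm:main}
Given a bipartite graph with $m$ edges and non-negative weights, and $0<\eps<1$, one can compute a matching $M$ and a cover $y$ with $w(M)\ge(1-\eps)|y|\ge(1-\eps)\OPT$ in expected time $O(m\eps^{-1/2}\log^{11/2}(2/\eps))$.
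\end{theorem}

The output is always correct, and only the running time is random. Arithmetic on reals, square roots, floors, $\lfloor\log_2(\cdot)\rfloor$ and uniform random draws count as unit-cost operations. The auction algorithm of \cite{ZH} is deterministic and supports certain vertex updates; we claim neither property.

Section~\ref{sec:add} obtains additive error $\eps n$ for weights in $[0,1]$. Section~\ref{sec:mult} turns this into Theorem~\ref{thm:main}.

\section{An algorithm with additive error}\label{sec:add}

In this section all weights lie in $[0,1]$, and we look for a matching $M$ and a cover $y$ with $|y|-w(M)=O(\eps n)$. We may assume that $\eps=2^{-H}$ for an integer $H\ge1$. Let $N=m+n$.

\subsection{The algorithm}

\para{Preprocessing.}
At most $2\eps n$ vertices have degree above $N/(\eps n)$. We delete their edges, and add $1$ to their dual values at the very end. This increases $|y|-w(M)$ by at most $2\eps n$. In the rest of the section $E$ and $\OPT$ refer to the remaining graph, while $N$ keeps its value.

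Next we add a vertex $\bot$ and an edge $v\bot$ of weight $0$ for every $v\in W$. Call the new edge set $\bar E$. Then $|\bar E|\le N$, and every $v\in W$ has degree at most $2N/(\eps n)$.

\para{Notation.}
Let $A\in\{0,1\}^{W\times\bar E}$ be the incidence matrix without the row of $\bot$, and let $a_e$ be its columns. The matching LP becomes $\max\{w^Tx: Ax=\one,\ x\ge0\}$. The \emph{slack} vector of $y\in\R^W$ is $s(y)=A^Ty-w$, and $y$ is a cover exactly when $s(y)\ge0$.

For the analysis, fix optimal solutions $x^*\in\{0,1\}^{\bar E}$ and $y^*\in[0,1]^W$. Let $s^*=s(y^*)$, so that $s^{*T}x^*=0$. For $x\ge0$ and $y\in\R^W$ define the primal and dual errors
\[
P(x)=s^{*T}x+\|Ax-\one\|_1,\qquad D(y)=|y|-\OPT=s(y)^Tx^*.
\]
Since $w^Tx=y^{*T}Ax-s^{*T}x$ and $0\le s^*_e\le2$, we have
\begin{equation}\label{eq:P}
w^Tx\ge\OPT-P(x),\qquad |P(x)-P(x')|\le4\|x-x'\|_1.
\end{equation}

\para{Barrier weights.}
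Let $p=12nH/N$. Every $e\in\bar E$ independently draws an integer \emph{level} $\ell_e\ge0$ with $\Pr[\ell_e\le i]=\min\{1,4^ip\}$ for $i\ge0$. Its barrier weight is $q_e=8^{-\ell_e}/H\le1$. A pair $(x,y)$ is \emph{$\mu$-centered} if $y\in[0,3]^W$ and
\[
s_e(y)\ge\mu,\qquad x_e\,s_e(y)\ge\mu q_e\qquad\text{for all }e\in\bar E.
\]

\para{Algorithm.}
Let $\alpha\in(0,1]$ be a constant that we fix in Section~\ref{sec:inv}. A phase receives a $\mu$-centered pair $(x,y)$ with slacks $s=s(y)$. From $x$ it builds the positive semidefinite matrix $R$ of Lemma~\ref{lem:R} below; we write $\|r\|_R^2=r^TRr$. It then approximately minimizes, over $\xi\in\R^{\bar E}_{>0}$, the function
\[
F(\xi)=\frac12\|A\xi-\one\|_R^2+\sum_{e\in\bar E}h_e(\xi_e),
\qquad h_e(t)=s_et+\frac{\alpha s_e}{2}t^2-\mu q_e\ln\frac{t}{q_e}.
\]
Each $h_e$ is strongly convex and tends to infinity at both ends of $(0,\infty)$. So $F$ has a unique minimizer $\hat\xi$, and $\nabla F(\hat\xi)=0$.

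\begin{algbox}{\textsc{RegularizedBarrier}$(G,\eps)$}
Preprocess $G$ and draw $q$. Set $x\leftarrow q$, $y\leftarrow\one$, $\mu\leftarrow1$.\\
While $\mu\ge\eps$: set $(x,y)\leftarrow\textsc{Phase}(x,y,\mu)$ and then $\mu\leftarrow\mu/8$.\\
Round $x$ to a matching $M$ (Lemma~\ref{lem:round}). Return $M$ and $y$.
\end{algbox}

\begin{algbox}{\textsc{Phase}$(x,y,\mu)$}
\begin{enumerate}
\item Build $R$ from $x$. Set $\xi\leftarrow q$, and repeat $\xi\leftarrow\textsc{Epoch}(\xi)$ a total of $O(H)$ times (Section~\ref{sec:time}).
\item Set $r\leftarrow A\xi-\one$ and $d\leftarrow Rr$. Let $f$ be the vector given by Lemma~\ref{lem:R}(i) for $r$.
\item Set $x'\leftarrow(\xi-f+\alpha x)/(1+\alpha)$ and $y'\leftarrow y+d/(1+\alpha)$.
\item Set $y''\leftarrow y'$ and scan $\bar E$ once. Whenever $s_e(y'')=-\delta<0$, add $\delta$ to $y''_v$ for each endpoint $v\in W$ of $e$.
\item Set $y^+_v\leftarrow\min\{y''_v,2\}+\mu$ for all $v$, and $x^+_e\leftarrow\max\{x'_e,\ \mu q_e/(8s_e(y^+))\}$ for all $e$.\\ Return $(x^+,y^+)$.
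\end{enumerate}
\end{algbox}

\begin{invariant}\label{inv:center}
Whenever the loop condition is tested, $(x,y)$ is $\mu$-centered.
\end{invariant}
\begin{proof}
Initially all slacks are at least $1$ and $x=q$. Line~4 only raises dual values, so it ends with a cover. Truncating a cover at $2$ leaves a cover. Hence $y^+\in[0,3]^W$ and all its slacks are at least $\mu$. Line~5 enforces the condition on the products.
\end{proof}

\subsection{Data structure}

Let $\chi_v\in\R^W$ be the unit vector of $v$ if $v\in U$, and its negative if $v\in V$. Put $\chi_\bot=0$. Then every edge $e=vv'\in\bar E$ has $a_e=\pm(\chi_v-\chi_{v'})$. For $r\in\R^W$ and $S\subseteq W$ write $r[S]=\sum_{v\in S}\chi_v^Tr$.

Given $x>0$, the \emph{bottleneck} $b_e$ of an edge $e$ is the largest $b\le1$ such that the endpoints of $e$ are connected by edges $e'\in\bar E$ with $x_{e'}\ge b$.

\begin{lemma}\label{lem:R}
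Given $x>0$, in time $O(NH^2)$ we can compute sets $S_v\subseteq W$ and numbers $c_v>0$ for $v\in W$, with each vertex in $O(H^2)$ sets, such that the symmetric matrix $R$ defined by
\[
r^TRr=24\sum_{v\in W}\frac{r[S_v]^2}{c_v}
\]
has the following properties. The hidden constants do not depend on $\alpha$.
\begin{itemize}
\item[(i)] For every $r\in\R^W$ we can find in time $O(NH^2)$ a vector $f\in\R^{\bar E}$ with $|f_e|\le\alpha x_e$ for all $e$ and $\|r-Af\|_1\le\frac1{12}\|r\|_R^2+9\eps n$.
\item[(ii)] $\|a_e\|_R^2=O(H^2/(\alpha b_e))$ for all $e\in\bar E$.
\item[(iii)] The spectral norm of $R$ is $O(\eps^{-4}/\alpha)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the standard fact that the marked vertices of a tree can be paired, with at most one left over, so that the tree paths between partners are edge-disjoint. To find the pairs in linear time, work upwards from the leaves and let each subtree pass at most one unpaired vertex to its parent.

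\emph{Construction.} All vertices of $W\cup\{\bot\}$ start \emph{active}. For $j=0,\dots,H$, stage $j$ computes a spanning forest $T_j$ of the graph on $W\cup\{\bot\}$ formed by the edges with $x_e\ge2^{-j}$. It then performs $H$ rounds. A round pairs the active vertices in each tree of $T_j$ as above. In each pair, one vertex $v\ne\bot$ becomes inactive and takes its partner as its \emph{parent} $\pi(v)$. After these rounds a tree with $k$ vertices has at most $\lceil\eps k\rceil$ active vertices. Call the tree \emph{large} if $k\ge1/\eps$. To end the stage, every active vertex $v\neq\bot$ in a large tree \emph{retires}, which means that it becomes inactive without a parent. At the end of stage $H$ all remaining active vertices of $W$ retire as well.

Let $S_v$ consist of $v$ and its descendants under $\pi$. If $v$ became inactive in stage $j$, we say that $S_v$ belongs to stage $j$, and we put $c_v=\alpha2^{-j}/(2H)$. A parent becomes inactive later than its child, so each vertex lies in at most $H+1$ sets of any one stage. The paths of one round have total length at most $n$, and we store them. The construction takes time $O(NH^2)$. Components only merge from one stage to the next, so during stage $j$ a vertex and its current ancestors lie in the same tree of $T_j$.

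\emph{Property (i).} Read $\chi_{\pi(v)}$ as $0$ if $v$ retired. Comparing the coefficients of each $\chi_v$ gives
\[
r=\sum_{v\in W}r[S_v]\,(\chi_v-\chi_{\pi(v)}).
\]
If $v$ has a parent, its term equals $Af^v$, where $f^v$ has entries $\pm r[S_v]$ on the stored path from $v$ to $\pi(v)$ and is zero elsewhere. Let $f$ be the sum of $f^v$ over all $v$ that have a parent and satisfy $|r[S_v]|\le c_v$. An edge $e$ is used at most once per round, and only in stages with $2^{-j}\le x_e$. Thus $|f_e|\le\sum_{j:2^{-j}\le x_e}\alpha2^{-j}/2\le\alpha x_e$.

It remains to bound the omitted terms. A term with $|r[S_v]|>c_v$ has $\ell_1$-norm at most $2r[S_v]^2/c_v$, and these bounds sum to at most $\frac1{12}\|r\|_R^2$. Any other omitted term belongs to a retired vertex and has norm at most $c_v$. The large trees of stage $j$ retire at most $2\eps(n+1)\le4\eps n$ vertices, each with $c_v\le2^{-j}$. The last step retires at most $n$ vertices, each with $c_v\le\eps$. The total is at most $9\eps n$.

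\emph{Property (ii).} Let $j\ge0$ be least with $2^{-j}\le b_e$. We claim that $a_e[S_v]=0$ for every set of a stage after $j$. We may assume $j<H$. The endpoints of $e$ then lie in one tree of $T_j$.

If this tree is large or contains $\bot$, then none of its vertices in $W$ is active after stage $j$, so no later set contains an endpoint of $e$. Otherwise, at the end of stage $j$ none of its vertices has retired and exactly one is active. The set of that vertex contains both endpoints. So every later set contains both endpoints or neither, and their signs cancel. This proves the claim. As $|a_e[S_v]|\le1$ always holds, we get $\|a_e\|_R^2\le\sum_{i\le j}O(H^22^i/\alpha)=O(H^2/(\alpha b_e))$.

\emph{Property (iii).} At the start of a stage, an active vertex of $W$ has at most $1/\eps$ descendants, counting itself, because it did not retire earlier. Each round at most doubles this bound, so $|S_v|\le\eps^{-2}$. Hence every row of $R$ has absolute sum at most $\eps^{-2}\sum_{j\le H}O(H^22^j/\alpha)=O(\eps^{-4}/\alpha)$.
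\end{proof}

\subsection{Running time}\label{sec:time}

The cost of a phase is governed by $\sum_e(s_eb_e)^{-1/2}$. In a dense graph most products $s_ex_e$ are far below $\mu$. The random weights ensure that $s_eb_e$ is nevertheless at least about $\mu/H$ for a typical edge. The proof combines the sampling lemma of Karger, Klein and Tarjan \cite{KKT} with a union bound over dual vectors.

\begin{lemma}\label{lem:q}
With probability at least $1/2$ both of the following hold, with absolute constants.
\begin{itemize}
\item[(i)] $\|q\|_1=O(n)$ and $\|Aq\|_2^2=O(n/\eps)$.
\item[(ii)] For every $\mu\ge\eps$ and every $\mu$-centered pair, $\sum_{e\in\bar E}(s_eb_e)^{-1/2}=O(N\sqrt{H/\mu})$.
\end{itemize}
In this case we call $q$ \emph{good}.
\end{lemma}

\begin{proof}
We have $\E q_e\le\sum_{i\ge0}4^ip\,8^{-i}/H=24n/N$. So $\E\|q\|_1\le24n$, and the degree bound gives $\E(Aq)_v\le48/\eps$. By independence and $q_e\le1$,
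\[
\E\|Aq\|_2^2\le\sum_{v}\big(\E(Aq)_v+1\big)\,\E(Aq)_v=O(n/\eps).
\]
By Markov's inequality, (i) holds with probability at least $3/4$.

For (ii), fix $y^\circ\in(\eps\mathbb Z\cap[0,3])^W$ and $i\ge0$ with $4^ip<1$. Order $\bar E$ by increasing slack under $y^\circ$, breaking ties in a fixed way. Call an edge \emph{$i$-light} if its endpoints are not connected by earlier edges of level at most $i$. Reveal the levels in this order. Whether an edge is $i$-light is known before its own level is revealed, and it then has level at most $i$ with probability $4^ip$. The $i$-light edges of level at most $i$ form a forest, so there are at most $n$ of them. Put $k=\lceil N4^{-i}\rceil$ and let $X$ be binomial with parameters $k$ and $4^ip$. The probability that more than $N4^{-i}$ edges are $i$-light is at most
\[
\Pr[X\le n]\le2^n\,\E\,2^{-X}\le2^n\exp(-k4^ip/2)\le2^n\exp(-6nH).
\]
There are at most $2^{(H+2)n}$ choices of $y^\circ$. There are at most $2^n$ choices of $i$, since $4^i<1/p\le n$. So, except with probability $(32\exp(-6))^{nH}<1/4$, every such choice has at most $N4^{-i}$ light edges. Assume that this is the case.

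Now take any $\mu$-centered pair and round $y$ down to a grid vector $y^\circ$. If $e'$ precedes $e$ in the order for $y^\circ$, then $s_{e'}\le s_e+2\eps\le3s_e$. Let $i(e)$ be the least $i\ge0$ such that $e$ is not $i$-light or $4^ip\ge1$. The endpoints of $e$ are connected by edges of level at most $i(e)$ and slack at most $3s_e$; in the second case $e$ itself is such an edge. Each of these edges has $x$-value at least $\mu8^{-i(e)}/(3Hs_e)$, and this number is below $1$. Hence $s_eb_e\ge\mu8^{-i(e)}/(3H)$. At most $N4^{1-i}$ edges have $i(e)=i$, so
\[
\sum_e(s_eb_e)^{-1/2}\le\sqrt{3H/\mu}\ \sum_{i\ge0}N4^{1-i}8^{i/2}=O(N\sqrt{H/\mu}).\qedhere
\]
\end{proof}

\para{Coordinate descent.}
Write $F=g+h$, where $g(\xi)=\frac12\|A\xi-\one\|_R^2$ and $h(\xi)=\sum_eh_e(\xi_e)$. Let
\[
\lambda_e=\alpha s_e,\qquad k_e=1+\Big\lfloor\sqrt{\|a_e\|_R^2/\lambda_e}\Big\rfloor,\qquad K=\sum_ek_e.
\]
The next routine and its analysis follow \cite{FR,QR}. We include the proof for completeness.

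\begin{algbox}{\textsc{Epoch}$(z)$}
Set $o\leftarrow0\in\R^{\bar E}$. For $i=1,\dots,3K$:
\begin{enumerate}
\item Pick $e$ with probability $k_e/K$. Let $\gamma=\partial_eg\big(z+o/(K+i)\big)$.
\item Let $t>0$ minimize $\gamma t+h_e(t)+\frac12k_e\lambda_e(t-z_e)^2$.
\item Set $o_e\leftarrow o_e+(K/k_e-K-i)(t-z_e)$, and then $z_e\leftarrow t$.
\end{enumerate}
Return $z+o/(4K)$.
\end{algbox}

\begin{lemma}\label{lem:epoch}
On input $z^0>0$, \textsc{Epoch} returns a vector $\xi>0$ with $\E F(\xi)-F(\hat\xi)\le\frac12\big(F(z^0)-F(\hat\xi)\big)$.
\end{lemma}

\begin{proof}
Let $z^i,o^i$ be the vectors after step $i$. Put $K_i=K+i$, $\xi^i=z^i+o^i/K_i$ and $\eta^i=z^{i-1}+o^{i-1}/K_i$. If step $i$ picks $e$, then
\begin{equation}\label{eq:rec}
K_i\eta^i=K_{i-1}\xi^{i-1}+z^{i-1},\qquad K_i\xi^i=K_i\eta^i+\frac K{k_e}(z^i-z^{i-1}).
\end{equation}
Unrolling this gives, for every edge $e$,
\[
K_i\xi^i_e=\Big(K-\frac K{k_e}\Big)z^0_e+\sum_{l=0}^{i-1}z^l_e+\frac K{k_e}z^i_e.
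\]
The coefficients are non-negative and sum to $K_i$, so $\xi^i>0$. Replace each $z_e^l$ on the right by $h_e(z_e^l)$, sum over $e$, and call the result $\Lambda_i$. By convexity $K_ih(\xi^i)\le\Lambda_i$. Hence the potential
\[
\Phi_i=K_i\,g(\xi^i)+\Lambda_i+\frac K2\sum_e\lambda_e(z^i_e-\hat\xi_e)^2
\]
is at least $K_iF(\xi^i)$.

Suppose that step $i$ picks $e$, and let $\delta=z^i_e-z^{i-1}_e$. The function $g$ is quadratic with $\partial_e^2g=\|a_e\|_R^2\le k_e^2\lambda_e$, so \eqref{eq:rec} gives
\[
K_i\,g(\xi^i)\le K_i\,g(\eta^i)+\frac K{k_e}\gamma\delta+\frac K2\lambda_e\delta^2.
\]
The function minimized in line~2 is $k_e\lambda_e$-strongly convex, so
\[
\gamma z^i_e+h_e(z^i_e)+\frac{k_e\lambda_e}2\big(\delta^2+(z^i_e-\hat\xi_e)^2\big)\le\gamma\hat\xi_e+h_e(\hat\xi_e)+\frac{k_e\lambda_e}2(z^{i-1}_e-\hat\xi_e)^2.
\]
Also $\Lambda_i-\Lambda_{i-1}=h(z^{i-1})+\frac K{k_e}\big(h_e(z^i_e)-h_e(z^{i-1}_e)\big)$. Together these give
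\[
\Phi_i-\Phi_{i-1}\le K_i\,g(\eta^i)-K_{i-1}\,g(\xi^{i-1})+h(z^{i-1})+\frac K{k_e}\Big(\gamma(\hat\xi_e-z^{i-1}_e)+h_e(\hat\xi_e)-h_e(z^{i-1}_e)\Big).
\]
The expectation of the right side over the choice of $e$ is
\[
K_i\,g(\eta^i)-K_{i-1}\,g(\xi^{i-1})+\nabla g(\eta^i)^T(\hat\xi-z^{i-1})+h(\hat\xi).
\]
By \eqref{eq:rec} we have $\hat\xi-z^{i-1}=(\hat\xi-\eta^i)+K_{i-1}(\xi^{i-1}-\eta^i)$. So convexity of $g$ bounds this expectation by $F(\hat\xi)$. Therefore $4K\,\E F(\xi^{3K})\le\Phi_0+3KF(\hat\xi)$. Finally, each $h_e$ is $\lambda_e$-strongly convex, so $\Phi_0\le KF(z^0)+K(F(z^0)-F(\hat\xi))$. The lemma follows.
\end{proof}

Call a phase \emph{accurate} if line~1 of \textsc{Phase} ends with $F(\xi)\le F(\hat\xi)+\zeta$, where $\zeta=\alpha\eps^{10}n$.

\begin{lemma}\label{lem:time}
Fix $\alpha$. If $q$ is good, then $O(H)$ epochs make a phase accurate with probability at least $1-1/(10H)$, and the phase takes time $O(N\mu^{-1/2}H^{9/2})$.
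\end{lemma}

\begin{proof}
Since $s_e\ge\mu$ and $\ln(t/q_e)\le t/q_e$, we have $F\ge0$. All slacks are at most $6$, so Lemmas~\ref{lem:R}(iii) and~\ref{lem:q}(i) give $F(q)=O(\eps^{-5}n)$. By Lemma~\ref{lem:epoch}, $O(H)$ epochs reduce the expected error to $\zeta/(10H)$. Markov's inequality gives the first claim.

Lemmas~\ref{lem:R}(ii) and~\ref{lem:q}(ii) give $K=O(N\mu^{-1/2}H^{3/2})$. We sample edges from a table that lists each $e$ exactly $k_e$ times. We store $(Az-\one)[S_v]$ and $(Ao)[S_v]$ for all $v$. Computing $\gamma$ and updating these sums involves only the $O(H^2)$ sets that contain an endpoint of $e$. Line~2 of \textsc{Epoch} amounts to solving a quadratic equation. So an epoch takes time $O(KH^2)$. The rest of the phase, including the computation of the $k_e$, takes time $O(NH^2+K)$.
\end{proof}

\subsection{The error invariant}\label{sec:inv}

\begin{lemma}\label{lem:contract}
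There is a constant $c_0\ge1$, independent of $\alpha$, such that if $q$ is good then every accurate phase satisfies
\[
P(x^+)+D(y^+)\le c_0\Delta,\qquad\text{where }\Delta=\alpha\big(P(x)+D(y)\big)+\mu n.
\]
\end{lemma}

\begin{proof}
No hidden constant in this proof depends on $\alpha$. Recall that $\eps\le\mu\le1$. Put $\hat r=A\hat\xi-\one$ and $\hat d=R\hat r$.

\emph{Step 1: the penalty pays for infeasibility.} For any $z\in\R^{\bar E}$ and $\rho=Az-\one$, the identities $s-s^*=A^T(y-y^*)$ and $s^{*T}x^*=0$ give
\[
s^T(z-x^*)=s^{*T}z+(y-y^*)^T\rho.
\]
Since $\|y-y^*\|_\infty\le3$, the case $z=x$ shows that $x^T(s+s^*)\le3(P(x)+D(y))$. For general $z$, let $f_\rho$ be the vector that Lemma~\ref{lem:R}(i) gives for $\rho$. Then
\[
|(y-y^*)^T\rho|\le|(s-s^*)^Tf_\rho|+3\|\rho-Af_\rho\|_1\le\alpha x^T(s+s^*)+\tfrac14\|\rho\|_R^2+27\eps n.
\]
Thus
\begin{equation}\label{eq:key}
s^T(z-x^*)\ge s^{*T}z-\tfrac14\|Az-\one\|_R^2-O(\Delta).
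\end{equation}

\emph{Step 2: comparison with $x^*$.} Let $F_0$ be $F$ without its logarithmic terms. Since $x^*$ is a $0$-$1$ vector with $Ax^*=\one$, we have $F_0(x^*)=s^Tx^*+\frac\alpha2D(y)$. Let $z$ be $\xi$ or $\hat\xi$, so that $F(z)\le F((z+x^*)/2)+\zeta$. Passing from $z$ to $(z+x^*)/2$ raises the logarithmic terms by at most $\mu\|q\|_1\ln2$. Convexity of $F_0$ now gives $F_0(z)\le F_0(x^*)+O(\mu n)$. With \eqref{eq:key} we obtain
\begin{equation}\label{eq:energy}
s^{*T}z+\alpha\sum_es_ez_e^2+\|Az-\one\|_R^2=O(\Delta)\qquad\text{for }z\in\{\xi,\hat\xi\}.
\end{equation}
All three terms on the left are non-negative.

\emph{Step 3: the primal error of $x'$.} From $|f_e|\le\alpha x_e$ we get $\xi/2\le x'\le\xi+2\alpha x$. Moreover $(1+\alpha)(Ax'-\one)=(r-Af)+\alpha(Ax-\one)$. So \eqref{eq:energy} and Lemma~\ref{lem:R}(i) give $P(x')=O(\Delta)$.

\emph{Step 4: $\xi$ is close to $\hat\xi$.} Expanding $F$ around $\hat\xi$, where its gradient vanishes, gives
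\[
\zeta\ge F(\xi)-F(\hat\xi)\ge\frac12\|r-\hat r\|_R^2+\mu\sum_eq_e\Big(\frac{\xi_e}{\hat\xi_e}-1-\ln\frac{\xi_e}{\hat\xi_e}\Big).
\]
The expression in parentheses is non-negative, and it exceeds $\ln2-\frac12>0$ on the set $B=\{e:\xi_e<\hat\xi_e/2\}$. Using Lemma~\ref{lem:R}(iii) we conclude that
\begin{equation}\label{eq:close}
\|d-\hat d\|_2^2\le\|R\|\cdot\|r-\hat r\|_R^2=O(\eps^6n),\qquad\sum_{e\in B}q_e=O(\eps n).
\end{equation}

\emph{Step 5: the dual error.} Let $\sigma_e=\mu q_e/\hat\xi_e>0$. The equation $\nabla F(\hat\xi)=0$ says that $\sigma_e=s_e+\alpha s_e\hat\xi_e+a_e^T\hat d$. Hence $\hat y=y+\hat d/(1+\alpha)$ has slacks
\begin{equation}\label{eq:slack}
s_e(\hat y)=\frac{\sigma_e+\alpha s_e(1-\hat\xi_e)}{1+\alpha}.
\end{equation}
By \eqref{eq:key} and the inequality $t(t-x^*_e)\ge-x^*_e/4$,
\[
\sigma^T(\hat\xi-x^*)=s^T(\hat\xi-x^*)+\alpha\sum_es_e\hat\xi_e(\hat\xi_e-x^*_e)+\|\hat r\|_R^2\ge-O(\Delta).
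\]
As $\sigma^T\hat\xi=\mu\|q\|_1$, this gives $\sigma^Tx^*=O(\Delta)$. By \eqref{eq:slack}, $D(\hat y)\le\sigma^Tx^*+\alpha D(y)=O(\Delta)$. By \eqref{eq:close}, $\|y'-\hat y\|_1=O(\eps n)$, so also $D(y')\le O(\Delta)$.

Since $1-t\ge-t^2$, equation \eqref{eq:slack} gives $s_e(\hat y)\ge-\alpha s_e\hat\xi_e^2$. So $\tilde y_v=\hat y_v+\sum_{e\ni v}\alpha s_e\hat\xi_e^2$ defines a cover, and $\|\tilde y-y'\|_1=O(\Delta)$ by \eqref{eq:energy}.

Line~4 of \textsc{Phase} is the usual local-ratio rule (see, e.g., \cite{PS}). When it meets an edge of slack $-\delta<0$, the differences $\tilde y_v-y''_v$ at the endpoints in $W$ sum to at least $\delta$. The update therefore lowers $\sum_v\max\{\tilde y_v-y''_v,0\}$ by at least $\delta$, while it raises $|y''|$ by at most $2\delta$. Consequently
\[
D(y^+)\le D(y')+2\|\tilde y-y'\|_1+\mu n\le O(\Delta).
\]

\emph{Step 6: the cost of centering.} Write $s^+=s(y^+)$. We have $0\le x^+_e-x'_e\le\mu q_e/s^+_e\le q_e$. We bound the total increase on three classes of edges.
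\begin{itemize}
\item Edges with $s^+_e\ge1$ contribute at most $\mu\|q\|_1=O(\mu n)$.
\item Edges of $B$ contribute $O(\eps n)$ by \eqref{eq:close}.
\item Edges with an endpoint in $Z=\{v\in W:|d_v-\hat d_v|>\mu\}$ contribute at most
\[
\sum_{v\in Z}(Aq)_v\le\|Aq\|_2\,\|d-\hat d\|_2/\mu=O(\eps n),
\]
by \eqref{eq:close} and Lemma~\ref{lem:q}(i).
\end{itemize}
Let $e$ be any other edge. As $s^+_e<1$, no endpoint of $e$ was truncated in line~5. So $y^+_v\ge y'_v+\mu\ge\hat y_v$ at its endpoints in $W$, and $s^+_e\ge\max\{\mu,s_e(\hat y)\}$. Also $x'_e\ge\xi_e/2\ge\hat\xi_e/4$. If $\hat\xi_e\le1$, then \eqref{eq:slack} gives $s^+_e\ge\sigma_e/2$, and so $x'_es^+_e\ge\mu q_e/8$. If $\hat\xi_e>1$, then $x'_es^+_e\ge\mu/4\ge\mu q_e/8$. In both cases $x^+_e=x'_e$.

Thus $\|x^+-x'\|_1=O(\mu n)$, and $P(x^+)=O(\Delta)$ by Step~3 and \eqref{eq:P}.
\end{proof}

We now fix $\alpha=1/(16c_0)$.

\begin{invariant}\label{inv:error}
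There is an absolute constant $c_1$ such that, if $q$ is good and all phases so far were accurate, then $P(x)+D(y)\le c_1\mu n$ whenever the loop condition is tested.
\end{invariant}
\begin{proof}
Initially $\mu=1$ and $P(q)+D(\one)=O(n)$. Choose $c_1\ge16c_0$ large enough for this case. By Lemma~\ref{lem:contract}, a phase that starts with error at most $c_1\mu n$ ends with error at most $(c_1/16+c_0)\mu n\le c_1(\mu/8)n$.
\end{proof}

\subsection{Approximation guarantee}

It remains to round $x$. After one sampling step we use the classical rounding by Euler partitions (see, e.g., \cite{Coh}).

\begin{lemma}\label{lem:round}
Given $x\ge0$ with $P(x)=O(\eps n)$, in time $O(NH)$ we can find a matching whose weight is at least $\OPT-O(\eps n)$ with probability at least $9/10$.
\end{lemma}

\begin{proof}
Round each $x_e$ independently to an adjacent multiple $\tilde x_e$ of $\eps^2$, preserving its expectation. The variance of $\tilde x_e$ is at most $\eps^2x_e$, so $\E\|A\tilde x-Ax\|_1\le\eps\sum_v\sqrt{(Ax)_v}=O(\eps n)$. Hence $\E P(\tilde x)=O(\eps n)$, and $P(\tilde x)=O(\eps n)$ with probability at least $9/10$.

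Visit the vertices in turn. If the load $(A\tilde x)_v$ exceeds $1$, lower the values at $v$, keeping them multiples of $\eps^2$, until the load is $1$. The total decrease is at most the initial value of $\|A\tilde x-\one\|_1$. Now discard the edges at $\bot$. By \eqref{eq:P} we are left with a fractional matching of weight at least $\OPT-O(\eps n)$.

For $i=2H,\dots,1$, consider the edges whose value is an odd multiple of $2^{-i}$. Partition them into closed and open trails so that each vertex of odd degree in this subgraph ends one open trail and no other vertex ends any. Along each trail alternately add and subtract $2^{-i}$, choosing the starting sign so that the weight does not drop. Closed trails have even length, so loads change only at the ends of open trails. At such an end the load was an odd multiple of $2^{-i}$, so it stays at most $1$. All values are now non-negative multiples of $2^{1-i}$. After the step $i=1$ they describe a matching.
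\end{proof}

By Lemmas~\ref{lem:q}, \ref{lem:time} and~\ref{lem:round}, with probability at least $\frac12\cdot\frac9{10}\cdot\frac9{10}$ the vector $q$ is good, each of the at most $H$ phases is accurate, and the rounding succeeds. Invariant~\ref{inv:error} then gives $|y|-w(M)=O(\eps n)$. The phase times form a geometric series with sum $O(N\eps^{-1/2}H^{9/2})$.

Both bounds can be checked by the algorithm. We discard any run that violates one of them and start again, which takes $O(1)$ runs in expectation. Dividing $\eps$ by a constant, we have proved the following.

\begin{theorem}\label{thm:add}
Given a bipartite graph with weights in $[0,1]$ and $0<\eps<1$, one can compute a matching $M$ and a cover $y$ with $|y|-w(M)\le\eps n$ in expected time $O((m+n)\eps^{-1/2}\log^{9/2}(2/\eps))$.
\end{theorem}

\section{Improving the approximation guarantee}\label{sec:mult}

The error $\eps n$ is too large if most vertices are unmatched or if most edges are light. We treat these two cases in turn. Isolated vertices are discarded throughout.

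\subsection{Graphs with many unmatched vertices}

\begin{lemma}\label{lem:nu}
Let a bipartite graph have $m$ edges, weights in $[0,t]$, and maximum matching cardinality $\nu$. For $0<\eps<1$, one can compute a matching $M$ and a cover $y$ with $|y|-w(M)\le\eps t\nu$ in expected time $O(m\eps^{-1/2}\log^{9/2}(2/\eps))$.
\end{lemma}

\begin{proof}
Scale the weights so that $t=1$. Let $C$ be the vertex set of a maximal matching. Then $|C|\le2\nu$ and $C$ meets every edge. Put $M_0=\emptyset$ and $\eps_i=(3/4)^i$.

In round $i\ge1$, let $Q$ consist of $C$ and the vertices matched by $M_{i-1}$. Each $u\in C$ in turn looks at its neighbors outside $Q$ that have not yet been picked in this round. If there are any, it picks one, $\phi(u)$, whose edge to $u$ is heaviest. Let $Q'$ be the set of picked vertices, so that $|Q\cup Q'|\le6\nu$. Apply Theorem~\ref{thm:add} with parameter $\eps_i$ to the subgraph induced by $Q\cup Q'$. This gives a matching $M_i$ and a cover $z$ of the subgraph with $|z|\le w(M_i)+6\eps_i\nu$.

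Extend $z$ by zeros. Put $y_u=z_u+z_{\phi(u)}$ where $\phi(u)$ is defined, and $y_v=z_v$ elsewhere. An edge outside the subgraph has the form $uv$ with $u\in C$ and $v\notin Q\cup Q'$. The vertex $v$ was available to $u$, so $w(uv)\le w(u\phi(u))\le y_u$. Hence $y$ covers the whole graph.

Since $z$ covers $M_{i-1}$, which lies inside $Q$, we have $\sum_{v\in Q'}z_v\le|z|-w(M_{i-1})$. Therefore
\begin{equation}\label{eq:col}
\OPT\le|y|\le2w(M_i)-w(M_{i-1})+12\eps_i\nu.
\end{equation}
Let $\delta_i=\OPT-w(M_i)$. Then $\delta_0\le\nu$, and \eqref{eq:col} gives $\delta_i\le\delta_{i-1}/2+6\eps_i\nu$. By induction $\delta_i\le18\eps_i\nu$. Using \eqref{eq:col} again,
\[
|y|-w(M_i)\le\delta_{i-1}+12\eps_i\nu\le36\eps_i\nu.
\]
We stop after the first round with $36\eps_i\le\eps$. The time bounds of the rounds grow geometrically, so the last one dominates.
\end{proof}

\subsection{Arbitrary weights}

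We use an approximate form of the decomposition theorem of Kao, Lam, Sung and Ting \cite{KLST}. As in the algorithm of Duan and Pettie \cite{DP}, each edge takes part in only $O(\log\eps^{-1})$ scales.

\para{Preprocessing.}
Assume again that $\eps=2^{-H}$ with $H\ge1$. Delete the edges of weight $0$ and scale the largest weight to $1$, so that $\OPT\ge1$. Let $\theta_e$ be the largest power of two that is at most $\eps w(e)$. For a power of two $t$, define
\[
w^t(e)=w(e)-\max\{t,\theta_e\}.
\]
Call $e$ \emph{frozen} at scale $t$ if $\theta_e>t$. The difference $w^t(e)-w^{2t}(e)$ is $0$ for frozen edges and $t$ for all others. Let $\nu_t$ be the largest cardinality of a matching among the edges with $w(e)>t$.

\begin{algbox}{\textsc{RegularizedBarrier+}$(G,\eps)$}
Set $M\leftarrow\emptyset$, $y\leftarrow0$, $t\leftarrow1$. While $t>\eps/n$:
\begin{enumerate}
\item Set $t\leftarrow t/2$. Define reduced weights $\omega(uv)=w^t(uv)-y_u-y_v$.
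\item Apply Lemma~\ref{lem:nu} to the edges with $\omega(e)>0$, weighted by $\omega$. Call the result $(M',y')$.
\item Augment $M$ along every component of $M\oplus M'$ that is an $M$-augmenting path.\\ Set $y\leftarrow y+y'$.
\end{enumerate}
Return $M$ and $\bar y=(y+t\one)/(1-\eps)$.
\end{algbox}

Let $\Gamma_t$ be the value of $|y|-w^t(M)$ at the end of scale $t$, with $\Gamma_1=0$.

\begin{invariant}\label{inv:scale}
At the end of each scale $t<1$, the vector $y$ is a cover for the weights $w^t$, and
\[
\Gamma_t\le\Gamma_{2t}+\eps t\nu_t+t\nu_{t/\eps}.
\]
\end{invariant}

\begin{proof}
Initially $y=0$ covers $w^1\le0$. Let $M$ and $y$ be the values at the start of scale $t$, and let $M^+$ be the matching at its end. By induction $s(uv)=y_u+y_v-w^{2t}(uv)$ is non-negative. We have $\omega(e)=-s(e)$ for frozen edges and $\omega(e)=t-s(e)$ for the others. So $\omega\le t$, and $\omega(e)>0$ implies $\theta_e\le t<w(e)$. Lemma~\ref{lem:nu} thus gives $|y'|\le\omega(M')+\eps t\nu_t$, and $y+y'$ covers $w^t$.

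Let $Y$ and $Y^+$ be the sums of $y_v$ over the vertices unmatched by $M$ and by $M^+$, respectively. Augmenting unmatches no vertex, so $Y^+\le Y$. We have $\Gamma_{2t}=Y+s(M)$, and
\[
\Gamma_t=Y^++|y'|-\omega(M^+)\le Y+\eps t\nu_t+\omega(M')-\omega(M^+).
\]
The matchings $M'$ and $M^+$ differ only on components of $M\oplus M'$ that are not $M$-augmenting. Hence $M^+\setminus M'\subseteq M$ and $|M'\setminus M^+|\le|M^+\setminus M'|$. Frozen edges have weight above $t/\eps$, so $M$ contains at most $\nu_{t/\eps}$ of them. It follows that
\[
\omega(M')-\omega(M^+)\le\sum_{e\in M^+\setminus M'}\big(t-\omega(e)\big)\le s(M)+t\nu_{t/\eps}.\qedhere
\]
\end{proof}

\para{Approximation factor.}
For the analysis, let $M_g$ be the greedy matching that scans the edges by decreasing weight. Its edges of weight above $t$ form a maximal matching among all such edges, so there are at least $\nu_t/2$ of them. Summing over all powers of two gives $\sum_tt\nu_t\le4w(M_g)\le4\OPT$. Since $\eps$ is a power of two, we also get $\sum_tt\nu_{t/\eps}\le4\eps\OPT$. By Invariant~\ref{inv:scale}, the last scale $t$ ends with $\Gamma_t\le8\eps\OPT$.

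As $w^t(e)\ge(1-\eps)w(e)-t$, the vector $\bar y$ is a cover for $w$, and so $\OPT\le|\bar y|$. Using $w^t\le w$ and $nt\le\eps\le\eps\OPT$, we get
\[
(1-\eps)|\bar y|=|y|+nt\le w(M)+9\eps\OPT\le w(M)+9\eps|\bar y|.
\]
Thus $w(M)\ge(1-10\eps)|\bar y|$.

\para{Running time.}
At scale $t$ only edges with $\theta_e\le t<w(e)$ can have positive reduced weight, so we inspect no others. Each edge satisfies this condition for at most $H+1$ of the $O(\log(n/\eps))$ scales. Bucketing produces the edge lists of all scales in time $O(mH)$. Line~3 takes time linear in the length of the current list, because we can follow the alternating paths from those endpoints of $M'$ that $M$ leaves unmatched. The calls to Lemma~\ref{lem:nu} receive $O(mH)$ edges in total, so they take expected time $O(m\eps^{-1/2}H^{11/2})$.

Dividing $\eps$ by a constant completes the proof of the main theorem.

\begin{mainagain}
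Given a bipartite graph with $m$ edges and non-negative weights, and $0<\eps<1$, one can compute a matching $M$ and a cover $y$ with $w(M)\ge(1-\eps)|y|\ge(1-\eps)\OPT$ in expected time $O(m\eps^{-1/2}\log^{11/2}(2/\eps))$.
\end{mainagain}

\end{document}
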